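\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title[Random tilings and strong approximation]
{Random tilings, the Gaussian free field and strong approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple the height function of a random domino tiling of the Aztec diamond, or of a random rhombus tiling of an abc-hexagon, with the Gaussian free field so that the error is of order one at each vertex in the bulk. We also find the smallest possible uniform error. It is of order $\sqrt{\log n}$ if any Gaussian field may be used, and it is asymptotic to $(\sqrt2\pi)^{-1}\sqrt{\log n\log\log n}$ for the free field regularized at the lattice scale. The coupling gives the optimal rate in Johansson's central limit theorem for the height in the bulk, and the tails of the height in the whole moderate deviation range. The proofs are based on a loop equation for non-intersecting paths and a filtering argument.
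\end{abstract}

\maketitle

\section{Introduction}
Let us first recall three facts about the simple random walk $S_k$, since they show what one can hope for in a random tiling. The variable $S_n/\sqrt n$ is asymptotically normal. The rescaled path converges in distribution to a Brownian motion $B$. Finally, by the theorem of Koml\'os, Major and Tusn\'ady, \cite{KMT}, $S$ and $B$ can be constructed on the same probability space so that $\max_{k\le n}|S_k-B_k|$ is of order $\log n$, and no coupling does better. The third statement is by far the strongest, because it concerns all positions and all scales at once.

The height function of a random tiling is a two-dimensional relative of the walk. The part of Brownian motion is played by the {\it Gaussian free field} $\Phi$ in the upper half plane $\HH$, which we normalize by
\begin{equation}\label{gff}
\E[\Phi(\zeta)\Phi(\zeta')]=\frac1{2\pi^2}\log\left|\frac{\zeta-\bar\zeta'}{\zeta-\zeta'}\right|.
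\end{equation}
Johansson, \cite{Jo}, showed that a diagonal of the Aztec diamond carries a Krawtchouk ensemble. From this he obtained an analogue of the first statement: under the uniform measure, height differences along a diagonal are asymptotically normal with logarithmic variance, \cite[theorem 2.7]{Jo}. The analogue of the second statement goes back to Kenyon, \cite{Ke}. For the Aztec diamond it was formulated in \cite{CJY} and proved in \cite{BG}, and for the hexagon it was proved in \cite{Pe}, see also \cite{Du}. It is now known for many other models and domains, \cite{BF}, \cite{BLR}, \cite{BoGG}, \cite{Hu2}. These are theorems on convergence in distribution or of moments.

In this paper we prove the analogue of the third statement. As far as we know this has not been done before for a tiling model. Let $H$ be the centered height function of the Aztec diamond of order $n$, normalized so that it counts particles, and let $\Phi_\ell(v)$ be the free field averaged over about $\ell$ lattice spacings around the vertex $v$. For any fixed weight on the vertical dominoes we construct a coupling in which
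\begin{equation}\label{intro}
\PP[|H(v)-\Phi_t(v)|>Ct]\le Ce^{-t^2},\qquad 1\le t\le n,
\end{equation}
for all $v$ in a compact part of the temperate zone. In particular $H(v)-\Phi_1(v)$ has bounded moments, and $\max|H-\Phi_t|=O(\sqrt{\log n})$ when $t=3\sqrt{\log n}$. We show that no Gaussian field gives a smaller order. For the field $\Phi_1$ we determine the best coupling up to a factor $1+o(1)$. Its error is
\[
\max|H-\Phi_1|=\Big(\frac1{\sqrt2\,\pi}+o(1)\Big)\sqrt{\log n\log\log n}.
\]
We do not treat vertices that approach the arctic ellipse.

The results are stated in section 2, where we also describe the tiling as a Markov chain of non-intersecting paths. In section 3 we couple one step of this chain with a white noise, and in section 4 we add up the steps and obtain (\ref{intro}). The optimal errors are found in section 5. In section 6 we show that the same results hold for rhombus tilings of a hexagon.

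Several ingredients come from earlier work. The loop equation for one step, and its use along complex characteristics to obtain the free field at the macroscopic scale, are due to Huang, \cite{Hu1}, and Gorin and Huang, \cite{GH}. The loop equation for a single row is that of \cite{BGG}, and the variance bound behind lemma \ref{conc} is due to Breuer and Duits, \cite{BD}. We estimate moments by Chatterjee's method, \cite{Ch1}. Stein identities were used for strong approximation in \cite{Ch2}, and our filtering construction is related to the martingale embeddings of \cite{EMZ}. The second moment argument in section 5 is the usual one in the detection of sparse signals, \cite{IS}. For a strong approximation in random matrix theory see \cite{LP}.

\section{The Aztec diamond}
\subsection{Basic definitions}
The Aztec diamond $A_n$ consists of the lattice squares contained in $|X|+|Y|\le n+1$. Fix $w>0$ and give a domino tiling of $A_n$ a probability proportional to $w^{\#\text{vertical dominoes}}$. Set $q=w^2/(1+w^2)$ and $p=1-q$.

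The centers of the squares, the {\it sites}, lie on the {\it rows} $X+Y=n-s$, $0\le s\le T=2n$. On each row we use the coordinate $x=(Y-X)/2$. Row $s$ has $n$ sites if $s$ is even and $n+1$ if $s$ is odd, with unit spacing and symmetric around $0$. A domino joins a site $x$ in some row $s$ to the site $x+\frac12$ (horizontal) or $x-\frac12$ (vertical) in row $s+1$. We call both these sites {\it particles} if $s$ is odd, and {\it holes} if $s$ is even. Row $s$ then has
\[
N_s=\lceil s/2\rceil\ \text{ particles and }\ M_s=n-\lfloor s/2\rfloor\ \text{ holes}.
\]
The particles in the odd rows are the zig-zag particles of \cite{Jo}. Let $H(s,x)$ be the number of particles of row $s$ in $(-\infty,x]$ minus its expectation. A {\it vertex} is a pair $v=(s,x)$ with $x$ halfway between two neighbouring sites. The domino height function $h$ satisfies $h-\E h=-4H$ at the vertices, compare \cite[sect.~2.3]{Jo}.

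Set $\gamma=\sqrt{pq}$, $b_s=(p-\frac12)(N_s-M_s)$ and
\begin{equation}\label{zs}
z_s(\zeta)=b_s+\gamma(M_s\zeta+N_s/\zeta),\qquad \rho_s=\sqrt{N_s/M_s},\qquad a_s=\gamma\sqrt{N_sM_s}.
\end{equation}
Then
\begin{equation}\label{imz}
\im z_s(\zeta)=\gamma M_s(1-\rho_s^2/|\zeta|^2)\im\zeta,
\end{equation}
and $z_s$ maps $\{\zeta\in\HH\,;\,|\zeta|>\rho_s\}$ conformally onto $\HH$. Denote the inverse by $\zeta_s$. The semicircle $|\zeta|=\rho_s$ goes to $J_s=(b_s-2a_s,b_s+2a_s)$. In the limit these intervals fill the interior of the arctic ellipse. For a vertex $v=(s,x)$ with $x\in J_s$ we write $\zeta_v=\zeta_s(x)$. Given a compact set $\cK\subset\HH$, let $\cV$ be the set of such vertices with $\zeta_v\in\cK$. On $\cV$ we have $s\asymp T-s\asymp n$ and $1+n|\zeta_u-\zeta_v|\asymp1+|u-v|$.

Let $P_z(u)=\pi^{-1}\im z/|z-u|^2$ be the Poisson kernel. We average both fields along the rows,
\[
H_\ell(v)=\int_{\mathbb R}H(s,u)P_{x+i\ell}(u)du,\qquad
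\Phi_\ell(v)=\int_{J_s}\Phi(\zeta_s(u))P_{x+i\ell}(u)du .
\]
Positive constants $c,C$ may depend on $w$ and $\cK$ but not on $n$, which we assume to be large.

\subsection{The approximation theorems}
\begin{theorem}\label{main}
For each $n$ there is a coupling of the random tiling with $\Phi$ with the following property. For every compact $\cK\subset\HH$ there are $C,\delta>0$ such that, for $v\in\cV$ and $1\le t\le\ell\le n$,
\begin{align}
\PP[|H_\ell(v)-\Phi_\ell(v)|>Ct(t/\ell)^\delta]&\le Ce^{-t^2},\label{main1}\\
\PP[|H(v)-\Phi_t(v)|>Ct]&\le Ce^{-t^2}.\label{main2}
\end{align}
\end{theorem}
We have not tried to find the best exponent $\delta$. What matters below is that $t$ may be as large as $\ell$, which is where the bounded slope of $H$ begins to be felt.

\begin{corollary}\label{cor}
Let $u,v\in\cV$.

{\rm(a)} $\PP[|H(v)-\Phi_1(v)|>Ct\sqrt{\log 2t}\,]\le Ce^{-t^2}$ for all $t\ge1$.

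{\rm(b)} In every Wasserstein metric $W_k$, $k<\infty$, the law of $H(u)-H(v)$ is at a bounded distance from $N(0,\pi^{-2}\log(2+|u-v|))$.

{\rm(c)} If $y/\sqrt{\log n}\to\infty$ and $y/n\to0$, then
\[
\log\PP[\pm H(v)>y]=-(1+o(1))\frac{\pi^2y^2}{\log(n/y)}.
\]
\end{corollary}
Part (b) gives the central limit theorem of \cite{Jo} in the bulk with the rate $(\log|u-v|)^{-1/2}$. This rate cannot be improved, since $H(u)-H(v)$ takes its values in a translate of $\mathbb Z$. The next theorem gives the optimal uniform errors.

\begin{theorem}\label{opt}
Assume that $\cK$ has an interior point.

{\rm(a)} With the infimum taken over all centered Gaussian vectors $(\Gamma(v))_{v\in\cV}$ and all couplings with the tiling,
\[
c\sqrt{\log n}\le\inf\E\max_{\cV}|H-\Gamma|\le C\sqrt{\log n}.
\]

{\rm(b)} Let $\mathfrak m=(\sqrt2\pi)^{-1}\sqrt{\log n\log\log n}$ and $\epsilon>0$. There are couplings of the tiling with $\Phi$ such that $\PP[\max_{\cV}|H-\Phi_1|\le(1+\epsilon)\mathfrak m]\to1$ as $n\to\infty$. For every sequence of couplings, $\PP[\max_{\cV}|H-\Phi_1|\le(1-\epsilon)\mathfrak m]\to0$.
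\end{theorem}
The constant in (b) does not depend on our way of regularizing $\Phi$. Circle averages of radius $1/n$, for example, differ from $\Phi_1$ by Gaussian variables of bounded variance, and this changes the maximum by $O(\sqrt{\log n})$.

\subsection{The Markov chain and the Krawtchouk ensemble}
Let $\Delta$ denote the Vandermonde determinant. We will use the following two properties of the rows.

\smallskip
(A) {\it The rows form a Markov chain and row $0$ is deterministic. In step $s$ either the particles ($\varsigma_s=1$) or the holes ($\varsigma_s=-1$) move, from $x_1<x_2<\cdots$ to $y_i=x_i+\xi_i-\frac12$, $\xi_i\in\{0,1\}$, with probability proportional to
\begin{equation}\label{step}
\frac{\Delta(y)}{\Delta(x)}\prod_i\phi^+(x_i)^{\xi_i}\phi^-(x_i)^{1-\xi_i}.
\end{equation}
Here $\phi^\pm=\phi_s^\pm$ are real affine functions, non-negative at the $x_i$, with $\phi^++\phi^-=1$. For $s\le T-2$ the number $\kappa=1+(\#x)(\phi^+)'$ is positive, and $\beta=-(\phi^+)'/\kappa$ equals $(M_s-M_{s+1})/M_{s+1}$.}

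\smallskip
(B) {\it The particles in each row form an orthogonal polynomial ensemble, i.e. their law is proportional to $\Delta(x)^2\prod\omega(x_i)$ for some weight $\omega$.}
\smallskip

For the Aztec diamond we take $\phi^+=p$ for even $s$ and $\phi^+(x)=\frac12-x/n$ for odd $s$. Both properties are well known, but let us check them. The map $f\mapsto\phi^+f(\cdot+\frac12)+\phi^-f(\cdot-\frac12)$ does not increase the degree of a polynomial, so the sum of (\ref{step}) over $\xi$ does not depend on $x$. In a row with $K+1$ sites the complement $x^c$ of $x$ satisfies
\[
\Delta(x^c)=\text{const}\cdot\Delta(x)\Big/\prod_i(K/2+x_i)!\,(K/2-x_i)!.
\]
Hence, for an allowed move at an odd $s$, (\ref{step}) is a constant times $\Delta(y^c)/\Delta(x^c)$. In the product of all the steps the Vandermonde determinants of the holes cancel. What remains is a constant times $w^{2d}$, where $d$ is the number of moves $-\frac12$ made at even $s$. The sum of the particle positions is zero in rows $0$ and $T$, and there are as many moves at odd $s$ as at even $s$. Therefore there are also $d$ moves $-\frac12$ at odd $s$, and $2d$ is the number of vertical dominoes. This proves (A).

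By \cite[theorem 2.2]{Jo}, (B) holds for odd $s$ with the Krawtchouk weight
\[
\omega_n(x)=\binom n{n/2+x}q^{n/2+x}p^{n/2-x}.
\]
We have $(\omega_n\phi^+)(y-\frac12)=p\,\omega_{n-1}(y)$ and $(\omega_n\phi^-)(y+\frac12)=q\,\omega_{n-1}(y)$. Summing over $\xi$ for fixed $y$, and using the multilinearity of $\Delta(x)$, we get (B) for the next row with the weight $\omega_{n-1}$.

Set
\[
L_s(z)=\int\frac{H(s,u)}{z-u}du,\qquad z\in\HH.
\]
This is the centered sum of $\log(z-x)$ over the particles, and
\[
H_\ell(s,x)=-\pi^{-1}\im L_s(x+i\ell).
\]
We write $\eta=\im z$, and $\|\cdot\|_k$ for the $L^k$-norm. The bound $\sum_{x\in x_0+\mathbb Z}|z-x|^{-2}\le C/\eta$, $\eta\ge1$, will be used without comment.

\begin{lemma}\label{conc}
Let $\cE_s(z)=\sup_{|z'-z|\le\eta/2}|L_s'(z')|$. Then $\|\cE_s(z)\|_k\le C\sqrt k/\eta$ for all $z\in\HH$ and $k\ge1$.
\end{lemma}
\begin{proof}
Let $f(x)=1/(z-x)$. An orthogonal polynomial ensemble with $N$ particles is determinantal, and its kernel $K$ is the projection in $L^2(\omega)$ on the polynomials of degree $<N$. The variances of the real and imaginary parts of $\sum f(x_i)$ add up to $\|(1-K)fK\|_{HS}^2$. This operator has rank at most one, since $fQ-Q(z)f$ is a polynomial of lower degree than $Q$. Hence both variances are at most $\eta^{-2}$.

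Let $g=\re f$ or $\im f$. If we tilt the measure by $\exp(y\sum g(x_i))$ we get another orthogonal polynomial ensemble. Thus the second derivative of $\log\E\exp(y\sum g(x_i))$ is at most $\eta^{-2}$ for all real $y$, which gives $\|L_s'(z)\|_k\le C\sqrt k/\eta$. Now use Cauchy's formula on the circle of radius $3\eta/4$ around $z$.
\end{proof}

Define
\[
\alpha_s(z)=\tfrac12+z_{s+1}(\zeta_s(z))-z .
\]
This function maps $\HH$ to the lower half plane. Set
\[
\lambda_s=\frac{N_{s+1}-N_s}{N_s}+\frac{M_s-M_{s+1}}{M_s},
\]
and let $\mu_s$ be the semicircle law on $J_s$ with total mass $\lambda_sa_s^2$ (for $s=0$, the mass $\gamma^2M_0$ at $b_0$). Its Stieltjes transform is $\lambda_s\gamma N_s/\zeta_s(z)$, so by (\ref{zs}),
\begin{equation}\label{mu}
\int\frac{d\mu_s(x)}{z-x}=\alpha_s(z)+\frac{M_s-M_{s+1}}{M_s}z+\text{a real constant}.
\end{equation}

Call $(s,z)$ {\it admissible} if $T-s\ge cn$, $|z|\le Cn$ and $\eta\ge2$, where $c$ and $C$ are arbitrary but fixed. Let $m_s(z)=\sum_i(z-x_i)^{-1}$, summed over the points that move in step $s$. Then $m_s-\E m_s=\varsigma_sL_s'$. Set
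\[
\bar V_s=\frac{\phi^+}{\phi^-}\exp\E m_s,\qquad \bar\alpha_s=\frac{\bar V_s}{1+\bar V_s},
\]
and let $\chi$ be the chordal metric on the Riemann sphere. A fixed M\"obius map is bi-Lipschitz for $\chi$, and $\chi(Ve^y,V)\le C|y|$ for all complex $V$ and $y$.

\begin{lemma}\label{mean}
If $(s,z)$ is admissible, then $\chi(\bar\alpha_s(z),\alpha_s(z))\le C\eta^{-1/2}$.
\end{lemma}
\begin{proof}
Let $s$ be odd. Then $\omega_n(z+\frac12)/\omega_n(z-\frac12)=F_+(z)/F_-(z)$, where $F_+=q(\frac{n+1}2-z)$ and $F_-=p(\frac{n+1}2+z)$. Set
\[
U=\prod_i\frac{z-x_i+1/2}{z-x_i-1/2}.
\]
The function $\E[F_+U+F_-/U]$ has no poles. In fact, the residue at $z$ from a configuration with a particle at $z-\frac12$ cancels the one from the configuration where this particle is moved to $z+\frac12$, and $F_\pm$ vanish at the ends of the row. Expanding at infinity we find
\begin{equation}\label{nek}
\E[F_+U+F_-/U]=F_++F_--N_s.
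\end{equation}
By lemma \ref{conc}, $\E U^{\pm1}=e^{\pm\E m_s}(1+O(1/\eta))$. Hence $\bar\alpha_s$ solves a quadratic equation whose coefficients are within $O(n/\eta)$ of those we get by clearing the denominators in
\[
\frac{q(n/2+z)}{1-\alpha}+\frac{p(n/2-z)}{\alpha}=n-N_s.
\]
With $\alpha=p-\gamma\zeta$ this becomes $\gamma M_s\zeta^2-(z-b_s)\zeta+\gamma N_s=0$, up to errors $O(1)$ in the coefficients. The root $\zeta_s(z)$ gives $\alpha_s$, and the root $\rho_s^2/\zeta_s(z)$ gives a point $\alpha^*$ in the closure of $\HH$. The largest coefficient is of order $n$, and therefore
\begin{equation}\label{roots}
\chi(\bar\alpha_s,\alpha_s)\chi(\bar\alpha_s,\alpha^*)\le\frac C\eta,\qquad
\chi(\alpha_s,\alpha^*)\asymp D(z)=\frac{|(z-b_s)^2-4a_s^2|^{1/2}}n .
\end{equation}
Thus $\bar\alpha_s$ is within $C\eta^{-1/2}$ of one of the roots. If $\eta^{1/2}D(z)$ is less than a large constant we are done. Otherwise, since $\eta^{1/2}D$ increases with $\eta$, continuity shows that the nearest root stays the same when we move $z$ upwards to the height $Kn$, where $K$ is a large constant. There $\E m_s=(\#x)/z+O(K^{-2})$, so that $\bar\alpha_s=\kappa^{-1}\phi^+(z)(1+O(1/K))$. This point has a chordal distance $\ge c$ to $\HH$, so the nearest root is $\alpha_s$.

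If $s$ is even, then $m_s+m_{s+1}=\log\frac{z+n/2}{z-n/2}+O(1/\eta)$, and hence
\[
\bar V_s=-\frac p{q\bar V_{s+1}}e^{O(1/\eta)}.
\]
In terms of $\alpha=V/(1+V)$, the map $V\mapsto-p/(qV)$ takes $p-\gamma\zeta$ to $p+\gamma/\zeta$. Furthermore $\alpha_s=p+\gamma/\zeta_s$, and $\zeta_{s+1}(z)=\zeta_s(z)+O(n^{-1/2})$ by the formula for the root of a quadratic equation. The even case therefore follows from the odd case.
\end{proof}

From now on we use only (A), (B), lemma \ref{mean} and the following features of (\ref{zs}): $\gamma\asymp1$, $T\asymp n$, $N_s\asymp s$, $M_s\asymp T-s$, the numbers $N_{s+1}-N_s$ and $M_s-M_{s+1}$ are $0$ or $1$ and not both $0$, $b_{s+1}-b_s=O(1)$, and $b_s$ and all the positions are $O(n)$.

\section{One step of the non-intersecting paths}
Let $\cF_s$ be generated by the rows $0,\dots,s$ and the auxiliary random variables that we will attach to the steps before $s$. These are independent of the tiling. We write $\E_s$ and $\|\cdot\|_{k,s}$ for the expectation and the $L^k$-norm given $\cF_s$, where always $k\ge2$. The noise in step $s$ is
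\[
\xi(f)=\sum_i(\xi_i-\E_s\xi_i)f(x_i).
\]

\begin{lemma}\label{fkg}
If $f$ is real and $|f|\le g$, then $\|\xi(f)\|_{k,s}\le2\|\xi(g)\|_{k,s}$.
\end{lemma}
\begin{proof}
A factor $d+\xi_j-\xi_i$, $d\ge1$, in (\ref{step}) satisfies the lattice condition, since $d^2\ge(d+1)(d-1)$. By the FKG inequality, \cite{FKG}, increasing functions of $\xi$ are positively correlated. If $0\le f\le g$ and $F(y)=|y|^k$, convexity gives
\[
\E_sF(\xi(g))\ge\E_sF(\xi(f))+\E_s[F'(\xi(f))\xi(g-f)]\ge\E_sF(\xi(f)).
\]
Apply this to the positive and negative parts of $f$.
\end{proof}

\subsection{The loop equation}
Following \cite{GH} we consider
\[
A^+=\frac{\phi^+(z)}\kappa\prod_i\frac{z-x_i+1-\xi_i}{z-x_i},\qquad
A^-=\frac{\phi^-(z)}\kappa\prod_i\frac{z-x_i-\xi_i}{z-x_i},
\]
and $R=A^++A^-$. Note that $R(\infty)=1$. Let $\sigma_i=1-2\xi_i$, and let $F^i$ denote a function $F$ of $\xi$ evaluated with $\xi_i$ replaced by $1-\xi_i$. At $x_i$ only $A^+$ can have a pole if $\sigma_i=1$, and only $A^-$ if $\sigma_i=-1$. The residue is $\sigma_i\tau_i$, where
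\[
\tau_i=\frac{\phi^{\sigma_i}(x_i)}\kappa\prod_{j\ne i}\frac{x_i+\sigma_i/2-y_j}{x_i-x_j}\ge0.
\]
A comparison with (\ref{step}) shows that
\begin{equation}\label{balance}
\PP[\xi\,|\,\cF_s]\,\tau_i(\xi)\ \text{ is unchanged when $\xi_i$ is replaced by $1-\xi_i$}.
\end{equation}
Since $R-1=\sum\sigma_i\tau_i/(z-x_i)$ it follows that, for any $F$,
\begin{equation}\label{stein}
\E_s[(R-1)F]=\frac12\sum_i\frac{\E_s[\sigma_i\tau_i(F-F^i)]}{z-x_i}.
\end{equation}
In particular $\E_sR=1$. The random measure $\hat\mu=\frac12\sum\tau_i\delta_{x_i}$ satisfies
\begin{equation}\label{muhat}
\int\frac{d\hat\mu(x)}{z-x}=\frac{A^+-A^-}2+\beta z+\text{a real constant}.
\end{equation}
Write $|A|=|A^+|+|A^-|$. The imaginary part of (\ref{muhat}), with $\beta\ge0$, and the definition of $A^\pm$ give, for $\eta\ge2$,
\begin{equation}\label{flip}
\sum_i\frac{\tau_i}{|z-x_i|^2}\le\frac{|A|}\eta,\qquad
R-R^i=\frac{\sigma_iR}{z-x_i}+O\Big(\frac{|A|}{|z-x_i|^2}\Big).
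\end{equation}

We will also need the argument of $R$. With $V=A^+/A^-$ and $\Xi=\sum_i\log(1-\xi_i/(z-x_i))$ we have
\begin{equation}\label{RXi}
R=\kappa^{-1}\phi^-e^{\Xi}(1+V),\qquad 0\le\im\Xi\le\pi,
\end{equation}
because $\im\Xi$ is the angle under which a union of disjoint intervals is seen from $z$. Suppose that a determination $\vartheta$ of $\arg R$ stays in a fixed interval of length $4$. After subtracting a fixed multiple of $2\pi$ we have $|\vartheta|\le\pi+2$, and then $\vartheta$ is the principal value whenever $|R-1|\le\frac12$. Consequently, for all values of $R$,
\begin{equation}\label{arg}
\vartheta=\im R+O(|R-1|^2)=\im\big(R-\tfrac12(R-1)^2\big)+O(|R-1|^3).
\end{equation}

\begin{lemma}\label{one}
Let $(s,z)$ be admissible, $\Lambda\ge1+|\alpha_s(z)|$ and $\varepsilon=\sqrt{k/\eta}+|L_s'(z)|$. If $\Lambda\varepsilon$ is less than a small constant $c_1$, then
\begin{align}
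\|R-1\|_{k,s}&\le C\Lambda\sqrt{k/\eta},\label{oneA}\\
\|\tfrac12(A^+-A^-)-\alpha_s+\tfrac12\|_{k,s}+\|\hat\mu(P_z)-\mu_s(P_z)\|_{k,s}&\le C\Lambda^2\varepsilon,\label{oneB}\\
\|\pi\xi(P_z)-\im R\|_{k,s}&\le C\Lambda^2k/\eta.\label{oneC}
\end{align}
For any value of $\varepsilon$,
\begin{equation}\label{oneD}
\|\xi(P_z)\|_{k,s}\le C\Lambda\sqrt{k/\eta}+C\Lambda^2\varepsilon^2.
\end{equation}
\end{lemma}
\begin{proof}
For every $\xi$,
\begin{equation}\label{V}
V=\bar V_s\exp(\varsigma_sL_s'(z)+O(1/\eta)).
\end{equation}
By lemma \ref{mean}, $\hat\alpha=V/(1+V)$ satisfies $\chi(\hat\alpha,\alpha_s)\le C\varepsilon$. Hence $|\hat\alpha-\alpha_s|\le C\Lambda^2\varepsilon\le\Lambda$. Since $A^+=\hat\alpha R$ we get $|A|\le C\Lambda|R|$.

Take $F=|R-1|^{k-2}(\bar R-1)$ in (\ref{stein}). We have
\[
|F-F^i|\le k|R-R^i|(|R-1|^{k-2}+|R^i-1|^{k-2}),
\]
and the two terms contribute equally by (\ref{balance}). From (\ref{flip}) we obtain
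\[
\E_s|R-1|^k\le Ck\eta^{-1}\E_s[|R-1|^{k-2}|A|^2].
\]
H\"older's inequality gives $\|R-1\|_{k,s}\le C\Lambda\sqrt{k/\eta}\,\|R\|_{k,s}$. If $c_1$ is small this proves (\ref{oneA}), also with $2k$ instead of $k$. Next, (\ref{oneB}) follows from $\frac12(A^+-A^-)=(\hat\alpha-\frac12)R$ and the imaginary parts of (\ref{mu}) and (\ref{muhat}), where the coefficients of $z$ differ by $O(n^{-2})$.

By (\ref{V}), $1+V$ changes only by a factor $1+O(\Lambda/\eta)$ when $\xi$ varies. Hence, by (\ref{RXi}), we can apply (\ref{arg}) to
\[
\vartheta=\pi\sum_i\xi_iP_z(x_i)+\text{an $\cF_s$-measurable term}+O(\Lambda/\eta).
\]
Subtracting the conditional expectation gives (\ref{oneC}). Finally, (\ref{oneD}) follows from (\ref{oneA}) and (\ref{oneC}) if $\Lambda\varepsilon<c_1$, and from $|\xi(P_z)|\le C$ otherwise.
\end{proof}

\subsection{The drift along a characteristic}
Fix a compact set $\cK'\subset\HH$ and then a large constant $\ell_0$. We say that $(s,z)$ is {\it on a characteristic} if $T-s\ge cn$ and $z=z_s(\zeta)$, where $\zeta\in\cK'$ and $\im z_{s+1}(\zeta)\ge\ell_0$. In that case $\alpha=\alpha_s(z)$ is bounded, and so is $\mu_s(P_z)$, by (\ref{mu}). Set
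\[
\Upsilon_s=-\pi^{-1}\im[L_{s+1}(z_{s+1}(\zeta))-L_s(z_s(\zeta))].
\]

\begin{lemma}\label{drift}
On a characteristic,
\begin{align}
\Upsilon_s-\E_s\Upsilon_s&=-\varsigma_s\xi(P_z)+O(1/\eta),\label{dr1}\\
\|\E_s\Upsilon_s\|_k&\le C(k\eta^{-2}+\sqrt k\,\eta^{-3/2}).\label{dr2}
\end{align}
\end{lemma}
\begin{proof}
Since $z_{s+1}(\zeta)-y_i=z+\alpha-x_i-\xi_i$, we get (\ref{dr1}) by expanding the logarithms to first order in $\xi_i$.

Write $\cE=\cE_s(z)$ and $\mathcal Q=\cE^2+\eta^{-1/2}\cE+\eta^{-3/2}$. We will show that $\E_s\Upsilon_s$ equals a non-random constant plus $O(\mathcal Q)$. Since $\E\Upsilon_s=0$, (\ref{dr2}) then follows from lemma \ref{conc}.

Set $\Omega=\varsigma_s[L_{s+1}(z+\frac12)-L_{s+1}(z-\frac12)]$. In the disc of radius $\eta/2$ around $z$ we have $|L_{s+1}'|\le\cE+C/\eta$. Thus $|\Omega|\le\cE+C/\eta$, and $L''_{s+1}=O(\mathcal Q)$ near $z$. Passing through the point $z-\frac12$ we obtain
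\begin{equation}\label{dr3}
-\pi\varsigma_s\Upsilon_s=\im(\Xi+\alpha\Omega)-\E\im\Xi+O(\mathcal Q).
\end{equation}
If $\cE>c$ this is $O(\mathcal Q)$, and so is any bounded constant. Hence we can assume that $\cE$ is small.

We have $V=V_0e^\Omega$, where $V_0=\bar V_se^{O(1/\eta)}$ is non-random. By lemma \ref{mean}, $V_0/(1+V_0)=\alpha+O(\eta^{-1/2})$, so that
\[
1+V=(1+V_0)\exp(\alpha\Omega+O(\mathcal Q)).
\]
By (\ref{RXi}), (\ref{arg}) and (\ref{oneA}), the conditional expectation of (\ref{dr3}) is now a bounded non-random constant plus $-\frac12\im\E_s(R-1)^2+O(\mathcal Q)$. Take $F=R-1$ in (\ref{stein}) and use (\ref{flip}). This gives
\[
\E_s(R-1)^2=\E_s\Big[R\int\frac{d\hat\mu(x)}{(z-x)^2}\Big]+O(\eta^{-2}).
\]
By the Schwarz-Pick lemma, $\alpha_s$ is bounded on the circle of radius $\eta/2$ around $z$. Cauchy's formula, (\ref{muhat}) and (\ref{oneB}) show that the last integral equals $-\alpha_s'(z)-\beta$ up to an error with conditional $L^2$-norm at most $C(\eta^{-1/2}+\cE)/\eta\le C\mathcal Q$. Since $\E_sR=1$ and $\|R\|_{2,s}\le C$ the lemma is proved.
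\end{proof}

\subsection{Coupling with a white noise}
Let $1\le s\le T-2$ and $\mu=\mu_s$. We will construct an $\cF_{s+1}$-measurable white noise $G=G_s$ on $L^2(\mu)$ which is independent of $\cF_s$ and close to $\xi$. The idea is to observe $\xi$ in Gaussian noise, the long wavelengths first, and to feed the innovations into the filter that would be correct if $\xi$ were itself a white noise.

Let $I_0$ be a half-open interval of length $\asymp n$ that contains $J_s$ and all possible $x_i$. For a dyadic subinterval $I$ of $I_0$, with halves $I'$ and $I''$, set
\[
\psi_I=1_{I'}-\frac{\mu(I')}{\mu(I)}1_I,
\]
where $0/0=1/2$. We add one more index, counted as an extra copy of $I_0$, for the function $1_{I_0}$. These functions are orthogonal and span $L^2(\mu)$. Put $v_I=\mu(\psi_I^2)$ and $X_I=\xi(\psi_I)$.

For the finitely many $I$ with $|I|\ge1$ we take independent Brownian motions $B_I$ and set, for $u\ge0$,
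\[
S_I(u)=\Big(\sqrt{u/|I|}-1/|I|\Big)_+,\qquad Y_I(u)=S_I(u)X_I+B_I(S_I(u)).
\]
Let $\cY_u$ be generated by $\cF_s$ and all the $Y_I$ up to time $u$, and let $\hat X_I(u)=\E[X_I|\cY_u]$. The innovations $W_I=Y_I-\int_0^\cdot\hat X_IdS_I$ are continuous $\cY$-martingales with brackets $\delta_{IJ}S_I$. By L\'evy's theorem the variables
\[
G(\psi_I)=\int_0^\infty\frac{v_I\,dW_I}{1+v_IS_I}
\]
are, given $\cF_s$, independent and $N(0,v_I)$. For $|I|<1$ we let $G(\psi_I)$ be new independent $N(0,v_I)$ variables. This defines $G$.

\begin{proposition}\label{white}
Let $(s,z)$ be on a characteristic, $0<\theta\le\frac12$ and $s\ge\theta^2n$. There is an $\cF_s$-measurable $\cR\ge0$ such that, for all $k\ge2$,
\[
\|\xi(P_z)-G(P_z)\|_{k,s}\le C\theta\sqrt{k/\eta}+\theta^{-C}k/\eta+\cR,\qquad
\|\cR\|_k\le\theta^{-C}k/\eta^2.
\]
\end{proposition}

The proof rests on the following estimate for a single coefficient, whose proof we postpone. Let $\cE_I$ be the supremum of $|L_s'(z)|$ over $\re z\in\bar I$, $\im z\in\{\theta^{16}|I|,\theta^8|I|\}$. Covering these segments by discs we get from lemma \ref{conc}
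\begin{equation}\label{EI}
\|\cE_I\|_k\le\theta^{-C}\sqrt k/|I|.
\end{equation}

\begin{lemma}\label{block}
Let $0<\theta\le\frac12$, $\theta^2n\le s\le T-cn$ and $\varepsilon_I=\sqrt{k/|I|}+\cE_I$. Then
\begin{equation}\label{bl}
\|X_I-G(\psi_I)\|_{k,s}\le C\theta\sqrt{k|I|}+\theta^{-C}|I|\varepsilon_I^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of proposition \ref{white}]
Let $f=P_z$, and let $f_I$ be its $\mu$-average over $I$ (its Lebesgue average if $\mu(I)=0$). We claim that $f_I\le C/|I|$. Fix a small $\epsilon>0$. If $\operatorname{dist}(z,I)\ge\epsilon n$, then $f\le C/n$ on $I$. Otherwise $\eta<\epsilon n$, so $\rho_s/|\zeta|=1-O(\epsilon)$ by (\ref{imz}), and $z=b_s+2a_s\cos\arg\zeta+O(\epsilon n)$. The density of $\mu$ is then $\ge c$ within the distance $2\epsilon n$ from $\re z$. Hence $\mu(I)\ge c|I|$, and the claim follows from $\mu(f)\le C$.

Let $\mathcal T$ be the set of dyadic $I$ with $|I|>\theta\operatorname{dist}(z,I)$. It contains the ancestors of each of its elements. The lengths in $\mathcal T$ exceed $\theta\eta$, and each length occurs at most $C/\theta$ times. The function
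\[
\tilde f=f_{I_0}1_{I_0}+\sum_{I\in\mathcal T}(f_{I'}-f_{I''})\psi_I
\]
equals $f_K$ on each maximal dyadic $K\notin\mathcal T$, and therefore $|f-\tilde f|\le C\theta f$ on $I_0$. By lemma \ref{fkg}, (\ref{oneD}) and $\mu(f^2)\le C/\eta$,
\[
\|(\xi-G)(f-\tilde f)\|_{k,s}\le C\theta\sqrt{k/\eta}+Ck/\eta+C|L_s'(z)|^2.
\]
Lemma \ref{block}, with $\theta^3$ instead of $\theta$, gives
\[
\|(\xi-G)(\tilde f)\|_{k,s}\le\sum_I\Big(C\theta^3\sqrt{k/|I|}+\theta^{-C}k/|I|+\theta^{-C}\cE_I^2\Big),
\]
summed over $\mathcal T$ and the extra index. Sum the geometric series, take $\cR=C|L_s'(z)|^2+\theta^{-C}\sum\cE_I^2$ and use (\ref{EI}).
\end{proof}

\begin{proof}[Proof of lemma \ref{block}]
Since $s\ge\theta^2n$, the density of $\mu$ is at most $C/\theta$, and we can take $\Lambda=C/\theta$ in lemma \ref{one} at all admissible points. The left hand side of (\ref{bl}) is always at most $C\theta^{-1}(|I|+k)$. Hence we may assume that $\varepsilon_I\le\theta^{C_1}$ with $C_1$ large. Set $\eta=\theta^{16}|I|$ and $\eta'=\theta^8|I|$. All of lemma \ref{one} then applies at the points over $\bar I$ with these two heights, and there
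\begin{equation}\label{bl0}
\|\hat\mu(P_z)-\mu(P_z)\|_{k,s}\le\theta^{-C}\varepsilon_I,\qquad\|\hat\mu(P_z)\|_{k,s}\le C/\theta.
\end{equation}
Call a random variable {\it small} if its norm $\|\cdot\|_{k,s}$ has a bound like the right hand side of (\ref{bl}).

We first reduce the problem to an integration by parts formula. Drop the index $I$ and set
\[
e(u)=\E[X-vB(S(u))\,|\,\cY_u]=(1+vS)\hat X-vY.
\]
Then
\[
\hat X=\frac{vY+e}{1+vS},\qquad d\,\frac{vY}{1+vS}=\frac{v\,dW}{1+vS}+\frac{ve\,dS}{(1+vS)^2}.
\]
Let $u_0=(1+\theta^{-2})^2/|I|$, so that $1/S(u_0)=\theta^2|I|$. We obtain
\[
X-G(\psi_I)=(X-\hat X(u_0))-\int_{u_0}^\infty\frac{v\,dW}{1+vS}
+\int_0^{u_0}\frac{ve\,dS}{(1+vS)^2}+\frac{e(u_0)}{1+vS(u_0)}.
\]
The norm of the first term is at most twice that of $X-Y(u_0)/S(u_0)$, which is normal with variance $\theta^2|I|$. The second term is normal with a smaller variance. The last two terms form an average of $e(u)$, $u\le u_0$, with total weight one. Thus it is enough to show that $e(u)$ is small for each $u\le u_0$.

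Fix such a $u$ and let $Z=\sum_J\psi_JB_J(S_J(u))$. This Gaussian function is independent of $\xi$, and
\[
\E Z(x)^2\le\sum_{J\ni x}S_J(u)\le Cu_0,\qquad \mu(\psi_IZ)=vB(S(u)).
\]
By the Cameron-Martin formula, the law of $\xi$ given $\cY_u$ is proportional to (\ref{step}) times $\exp\sum_J(Y_JX_J-S_JX_J^2/2)$. If we replace $\xi_i$ by $1-\xi_i$ and keep $Y$ fixed, the exponent changes by
\[
\Theta_i=\sigma_iZ(x_i)-\tfrac12\sum_JS_J\psi_J(x_i)^2.
\]
Since $1+\tanh(\Theta/2)=e^\Theta(1+\tanh(-\Theta/2))$, it follows from (\ref{balance}) that
\[
\E[\sigma_i\tau_i(1+\tanh(\Theta_i/2))\,|\,\cY_u]=0.
\]
Here $\sigma_i\tanh(\Theta_i/2)=\frac12Z(x_i)+O(Z(x_i)^2+u_0)$. Multiply by $\varphi(x_i)$, where $\varphi=P_{i\eta}*\psi_I$, and sum over $i$. By (\ref{bl0}) the error terms have a total norm at most $Cku_0|I|/\theta\le\theta^{-C}k$, so they are small. Furthermore
\[
\sum_i\sigma_i\tau_i\varphi(x_i)=-\frac1\pi\int\psi_I(x)\im R(x+i\eta)dx,
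\]
which by (\ref{oneC}) equals $-\xi(\varphi)$ up to a small term. We conclude that
\[
\E[\xi(\varphi)-\hat\mu(\varphi Z)\,|\,\cY_u]\quad\text{is small}.
\]
It remains to see that $\xi(\varphi-\psi_I)$ and $\hat\mu(\varphi Z)-\mu(\psi_IZ)$ are small.

If $K\subseteq I$ is an interval with endpoints $x'$ and $x''$, then
\begin{equation}\label{dom}
|P_{i\eta}*1_K-1_K|\le C\eta'(P_{x'+i\eta'}+P_{x''+i\eta'}).
\end{equation}
In fact, at the distance $d$ from the nearest endpoint the left hand side is at most $C\min(1,\eta|I|/d^2)$, and $\eta|I|=\eta'^2$. By lemma \ref{fkg} and (\ref{oneD}),
\[
\|\xi(\varphi-\psi_I)\|_{k,s}\le C\theta^{-1}\sqrt{k\eta'}+\theta^{-C}|I|\varepsilon_I^2,
\]
so this variable is small. Next, $S_J(u)=0$ for $|J|\le1/u_0$. Hence $I$ can be divided into at most $C\theta^{-4}$ dyadic intervals $K$ on which $\psi_IZ$ is constant. By (\ref{bl0}) and (\ref{dom}),
\[
\|\hat\mu(|\varphi-\psi_I|)\|_{k,s}+\|\hat\mu(K)-\mu(K)\|_{k,s}\le C\eta'/\theta+\theta^{-C}|I|\varepsilon_I.
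\]
Since $Z$ is independent of $\hat\mu$, we get
\[
\|\hat\mu(\varphi Z)-\mu(\psi_IZ)\|_{k,s}\le C\sqrt{ku_0}\,\theta^{-4}\big(\theta^7|I|+\theta^{-C}|I|\varepsilon_I\big).
\]
As $\sqrt{ku_0}\le2\theta^{-2}\sqrt{k/|I|}$, this is also small.
\end{proof}

\section{Coupling with the free field}
\subsection{Construction of the field}
Let $U_j$ be the Chebyshev polynomials of the second kind. For $1\le r\le T-2$ and $j\ge1$ the variables
\[
g_{r,j}=\frac{\varsigma_r}{a_r\sqrt{\lambda_r}}\,G_r\Big(U_{j-1}\Big(\frac{\cdot-b_r}{2a_r}\Big)\Big)
\]
are independent and standard normal. We attach further independent standard normal variables $g_{0,j}$ to step $0$, and set
\[
\Psi_r(\zeta)=\frac1\pi\sum_{j\ge1}\Big(\frac{\rho_{r+1}^{2j}-\rho_r^{2j}}j\Big)^{1/2}g_{r,j}\im\zeta^{-j},\qquad|\zeta|>\rho_{r+1}.
\]
For $\zeta=\rho e^{i\vartheta}$, $\zeta'=\rho'e^{i\vartheta'}$ and $\rho\le\rho'$, the covariance (\ref{gff}) equals
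\[
\frac1{\pi^2}\sum_{j\ge1}\frac1j\Big(\frac\rho{\rho'}\Big)^j\sin j\vartheta\sin j\vartheta'.
\]
Hence the sine coefficients of $\sum_{r<s}\Psi_r$ on the semicircles $|\zeta|=\rho_s$, $1\le s<T$, have the same joint law as those of the free field. We sample $\Phi$ conditionally on having these coefficients. This is the coupling in theorem \ref{main}. By the conformal invariance of harmonic measure, and since $L_0=0$,
\begin{equation}\label{sums}
\Phi_\ell(s,x)=\sum_{r<s}\Psi_r(\zeta),\qquad H_\ell(s,x)=\sum_{r<s}\Upsilon_r,\qquad\zeta=\zeta_s(x+i\ell).
\end{equation}

Let $(r,z)$ be on a characteristic. By (\ref{imz}), $1-\rho_{r+1}^2/|\zeta|^2\asymp\eta/n$, and thus
\begin{equation}\label{psi1}
\var\Psi_r(\zeta)\le\log\frac{|\zeta|^2-\rho_r^2}{|\zeta|^2-\rho_{r+1}^2}\le\frac C\eta.
\end{equation}
For $r\ge1$ the generating function of the $U_j$ gives
\[
-\varsigma_rG_r(P_z)=\frac1\pi\sum_{j\ge1}\sqrt{\lambda_r}\,\rho_r^j\,g_{r,j}\im\zeta^{-j}.
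\]
Since $\log(\rho_{r+1}^2/\rho_r^2)=\lambda_r+O(\lambda_r^2)$, the numbers $(\rho_{r+1}^{2j}-\rho_r^{2j})/j$ and $\lambda_r\rho_r^{2j}$ differ by at most $Cj\lambda_r^2\rho_{r+1}^{2j}$. Using $(\sqrt y-\sqrt{y'})^2\le|y-y'|$ we obtain, for $r\ge\theta^2n$,
\begin{equation}\label{psi2}
\var[\Psi_r(\zeta)+\varsigma_rG_r(P_z)]\le C(\lambda_rn/\eta)^2\le C\theta^{-4}\eta^{-2}.
\end{equation}

\subsection{Summation along a characteristic}
We need an elementary estimate. Suppose that $\E D=0$ and $\|D\|_k\le\mathcal A\sqrt k+\mathcal Bk+\cR$ for all $k\ge2$, with constants $\mathcal A,\mathcal B,\cR$. Then
\begin{equation}\label{bern}
\E e^{yD}\le\exp\big(Cy^2(\mathcal A^2+\mathcal B^2)+C|y|\cR\big),\qquad|y|\mathcal B\le c.
\end{equation}
To see this write $D=D'+D''$, where $D'$ is the point in $[-3\cR,3\cR]$ closest to $D$. Then $|D'-\E D'|\le6\cR$. By Markov's inequality $\PP[|D''|>3(\mathcal A\sqrt k+\mathcal Bk)]\le3^{-k}$, so $D''-\E D''$ satisfies the usual Bernstein bound.

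\begin{proof}[Proof of theorem \ref{main}]
Let $v=(s,x)\in\cV$. The points $\zeta=\zeta_s(x+i\ell)$, $\ell\le n$, lie in a compact set $\cK'\subset\HH$. We can assume that $\ell\ge\ell_0$, since there is nothing to prove for bounded $t$. All the pairs $(r,z_r(\zeta))$, $r<s$, are then on a characteristic, and by (\ref{zs}),
\[
\eta_r=\im z_r(\zeta)\asymp\ell+s-r,\qquad\eta_r\ge\ell.
\]
The variables $D_r=\Upsilon_r-\E_r\Upsilon_r-\Psi_r(\zeta)$ are martingale differences, and by (\ref{sums}),
\[
H_\ell(v)-\Phi_\ell(v)=\sum_{r<s}D_r+\sum_{r<s}\E_r\Upsilon_r.
\]

Write $\nu=t/\ell$ and $\theta_r=c_2(t/\eta_r)^\delta$. Here the constant $c_2\le\frac12$ is such that $c_2^2n\le s/2$. We take $\delta\le\frac14$ so small that the powers of $1/\theta_r$ in proposition \ref{white} and in (\ref{psi2}) are at most $C(\eta_r/t)^{1/4}$. We claim that
\[
\|D_r\|_{k,r}\le\mathcal A_r\sqrt k+\mathcal B_rk+\cR_r,\qquad k\ge2,
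\]
where $\mathcal A_r$ and $\mathcal B_r$ are non-random, $\cR_r$ is $\cF_r$-measurable, and
\[
\sum_{r<s}\mathcal A_r^2\le C\nu^{2\delta},\qquad\mathcal B_r=Ct^{-1/4}\eta_r^{-3/4},\qquad\|\cR_r\|_k\le Ckt^{-1/4}\eta_r^{-7/4}.
\]
If $r\ge\theta_r^2n$ we use (\ref{dr1}), proposition \ref{white} and (\ref{psi2}), which give $\mathcal A_r=C\theta_r\eta_r^{-1/2}$. The remaining $r$ are less than $s/2$. They have $\eta_r\asymp n$, so there are at most $Cn(t/n)^{2\delta}$ of them. For these we use (\ref{dr1}), (\ref{oneD}) and (\ref{psi1}), which give $\mathcal A_r=Cn^{-1/2}$. This proves the claim.

Note that $\mathcal B_r\le C\nu^{3/4}/t$ and $\sum\mathcal B_r^2\le C\nu^{1/2}$. We can therefore apply (\ref{bern}) conditionally on $\cF_r$ with $y=\pm ct\nu^{-\delta}$. Markov's inequality for the resulting supermartingales gives
\[
\PP\Big[\Big|\sum D_r\Big|>Ct\nu^\delta+C\sum\cR_r\Big]\le2e^{-t^2}.
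\]
With $k=2t^2$ we have $\|\sum\cR_r\|_k\le Ct\nu^{3/4}$, and $\|\sum\E_r\Upsilon_r\|_k\le Ct\nu^{1/2}$ by (\ref{dr2}). Another application of Markov's inequality proves (\ref{main1}).

Since $x$ is halfway between two sites, $|L_s''(x+iy)|\le C/y$ for all $y>0$. Hence
\[
|H(v)-H_t(v)|\le\int_0^t|L_s'(x+iy)|dy\le t|L_s'(x+it)|+Ct.
\]
By lemma \ref{conc}, $\PP[|L_s'(x+it)|>C]\le e^{-t^2}$, and (\ref{main2}) follows from (\ref{main1}) with $\ell=t$.
\end{proof}

\subsection{Fluctuations of the height}
It is convenient to split the free field into scales. Let $\varrho\ge0$ be a smooth, radial, positive definite function, supported in the unit disc and with $\varrho(0)=1$. On an extension of the probability space we can write $\Phi=F_{0,\infty}$, where $F_{t,d}$ is Gaussian with covariance
\[
\frac1{2\pi^2}\int_{t/n}^{d/n}\Big[\varrho\Big(\frac{\zeta-\zeta'}y\Big)-\varrho\Big(\frac{\zeta-\bar\zeta'}y\Big)\Big]\frac{dy}y,
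\]
and disjoint ranges of scales give independent summands. We write $F_{t,d}(v)$ for the value at $\zeta_v$. If $d=o(n)$, then on $\cK$ the field $F_{t,d}$ has variance $(2\pi^2)^{-1}\log(d/t)$ and non-negative covariances, which vanish at distances larger than $d/n$. Furthermore
\begin{equation}\label{compare}
\var[\Phi_\ell(v)-F_{\ell,\infty}(v)]\le C,\qquad v\in\cV,\ 1\le\ell\le n,
\end{equation}
because both variances and the covariance are $(2\pi^2)^{-1}\log(n/\ell)+O(1)$. For the variance of $\Phi_\ell(v)$ this follows from (\ref{sums}), which gives the value $(2\pi^2)^{-1}\log(|\zeta^2-\rho_s^2|/(|\zeta|^2-\rho_s^2))$. The covariance is the integral over $J_s$ of
\[
-(2\pi^2)^{-1}\log(|\zeta_s(u)-\zeta_v|+\ell/n)+O(1)
\]
against $P_{x+i\ell}(u)du$, and here $|\zeta_s(u)-\zeta_v|\le C|u-x|/n$.

\begin{proof}[Proof of corollary \ref{cor}]
By (\ref{compare}), $\var[\Phi_1(v)-\Phi_t(v)]\le C\log2t$, so (a) follows from (\ref{main2}) if $t\le n$. For $t>n$ we use $|H|\le Cn$ instead. Part (b) follows from (a) and (\ref{compare}), since $F_{1,\infty}(u)-F_{1,\infty}(v)$ has variance $\pi^{-2}\log(2+|u-v|)+O(1)$. In (c) we take $t=4y/\sqrt{\log(n/y)}$. Then $t\to\infty$, $t=o(y)$ and $\log(n/t)\sim\log(n/y)$, so that
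\[
\PP[\Phi_t(v)>y\pm Ct]=\exp(-(1+o(1))\pi^2t^2/16).
\]
This is much larger than the right hand side of (\ref{main2}), which proves (c).
\end{proof}

\section{The optimal uniform error}
In this section we prove theorem \ref{opt}. We will use repeatedly that the maximum of $O(n^2)$ centered Gaussian variables of bounded variance is $O(\sqrt{\log n})$ with probability tending to one.

\subsection{Lower bounds}
Let $1\le d\le\log n$. Since $\cK$ has an interior point, we can choose a family $\mathcal P$ of at least $cn^2/d^2$ pairs $v,v'\in\cV$ with the following properties. The two vertices of a pair lie in the same row at a distance at most $C_2d$, and the images in $\HH$ of all the chosen vertices are more than $d/n$ apart. Write $\nabla f=f(v)-f(v')$. Then $|\nabla H|\le C_2d$ and $\var\nabla F_{d,\infty}\le C$. The variables $\nabla F_{t,d}$ for the different pairs are independent, with variance $\pi^{-2}\log(d/t)$.

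Take $d=\sqrt{\log n}$. Since $|\mathcal P|=n^{2-o(1)}$, we have $\max_{\mathcal P}\nabla F_{1,d}=(2+o(1))\mathfrak m$ in probability. By (\ref{compare}) the same is true for $\nabla\Phi_1$. In any coupling
\[
2\max_{\cV}|H-\Phi_1|\ge\max_{\mathcal P}\nabla\Phi_1-C_2d,
\]
and this proves the lower bound in (b).

For (a) we take $d=Kt$ and $t=\sqrt{(\log n)/J}$, where the constant $K$ and the integer $J$ will be chosen in this order. In the coupling of theorem \ref{main},
\[
\PP[|\nabla H-\nabla F_{t,d}|>C_3t]\le Ce^{-t^2},
\]
with $C_3$ independent of $K$ and $J$. Fix $K$ so large that $p_0=\PP[\nabla F_{t,d}>2C_3t]\ge e^{-t^2/2}$ for all large $t$. Consider $J$ independent copies of this coupling. The number of pairs with $\nabla F_{t,d}>2C_3t$ in all the copies is binomial with mean $|\mathcal P|p_0^J\ge n$. The expected number of those for which $\nabla H\le C_3t$ in some copy is at most $CJ|\mathcal P|p_0^{J-1}e^{-t^2}=o(|\mathcal P|p_0^J)$. Hence $J$ independent height functions satisfy
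\begin{equation}\label{copies}
\E\max_{\mathcal P}|\nabla H^{(1)}+\dots+\nabla H^{(J)}|\ge(1-o(1))JC_3t.
\end{equation}
Now let $\Gamma$ be any centered Gaussian vector coupled with $H$, and set $m=\E\max_{\cV}|H-\Gamma|$. The sum of $J$ independent copies of $\Gamma$ has the law of $\sqrt J\,\Gamma$. Therefore the left hand side of (\ref{copies}) is at most
\[
\sqrt J\,\E\max_{\mathcal P}|\nabla\Gamma|+2Jm\le\sqrt J\,C_2Kt+4Jm.
\]
If $\sqrt J\ge2C_2K/C_3$ we get $m\ge C_3t/9$, which is the lower bound in (a).

\subsection{Upper bounds}
Let $t=3\sqrt{\log n}$. By (\ref{main2}), $\max_{\cV}|H-\Phi_t|\le Ct$ outside an event of probability $O(n^{-7})$. The $L^2$-norm of this maximum is $O(n^2)$, so $\Gamma=\Phi_t$ gives the upper bound in (a).

For (b) the coupling of theorem \ref{main} is not good enough, since the maximum of $F=F_{1,t}$ is about $\sqrt2\,\mathfrak m$. We will lift the tiling around the high peaks of $F$ and lower it around the deep ones. This is possible because the peaks are so few that the lifting cannot be detected.

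Let $m=(1+\epsilon)\mathfrak m$ and $\Lambda=\exp\sqrt{\log n}$, and measure distances by $n|\zeta-\zeta'|$. Call $v\in\cV$ a {\it peak} if $|F(v)|>m$. Since $\var F(v)\sim(4\pi^2)^{-1}\log\log n$, and the covariances are non-negative,
\[
\PP[|F(v)|>m]\le n^{-1-\epsilon},\qquad\PP[|F(u)-F(v)|>2m]\le n^{-2-2\epsilon}.
\]
There are $n^{2+o(1)}$ pairs of vertices at distance at most $5\Lambda^2$. Hence, with probability tending to one,
\begin{itemize}
\item[(i)] $|F|\le2m$ on $\cV$;
\item[(ii)] $|F(u)-F(v)|\le2m$ if the distance is at most $5\Lambda^2$;
\item[(iii)] no two peaks have a distance in $(t,5\Lambda^2]$.
\end{itemize}
On this event the peaks form clusters of diameter at most $t$, which are more than $5\Lambda^2$ apart, and $F$ has a constant sign on each cluster. Let $\Sigma$ contain the vertex with the largest $|F|$ from each cluster. Outside the event let $\Sigma$ be empty. Let $\omega_v$ be $1$ within the distance $\Lambda$ from $\zeta_v$, $0$ beyond the distance $\Lambda^2$, and harmonic in between. Set
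\[
f=\sum_{v\in\Sigma}\operatorname{sgn}F(v)\,(|F(v)|-m)\,\omega_v.
\]
If (i)--(iii) hold, then
\begin{equation}\label{fit}
|F(u)-f(\zeta_u)|\le m,\qquad u\in\cV.
\end{equation}
This is clear unless $u$ is within $\Lambda^2$ from some $v\in\Sigma$, say with $F(v)>m$. In that case $0\le f(\zeta_u)\le F(v)-m\le F(u)+m$ by (ii). If $F(u)>m$, then $u$ belongs to the cluster of $v$, and $f(\zeta_u)=F(v)-m\ge F(u)-m$. This proves (\ref{fit}).

Replace the summand $F$ in $\Phi$ by an independent copy. We get a free field $\tilde\Phi$ which is independent of $f$. By the Cameron-Martin formula, the law of $\tilde\Phi+f$ has a density with respect to that of the free field, and the second moment of this density is $\E\exp\langle f,f'\rangle$. Here $f'$ is an independent copy of $f$, built from $\Sigma'$, and $\langle\cdot,\cdot\rangle$ is a constant times the Dirichlet form. We have $\langle\omega_v,\omega_v\rangle\le C/\log\Lambda$. Therefore $\langle f,f'\rangle\le yJ$, where $y=Cm^2/\log\Lambda=o(\log n)$ and $J$ is the number of pairs in $\Sigma\times\Sigma'$ at distance at most $2\Lambda^2$. A point of $\Sigma$ or $\Sigma'$ belongs to at most one such pair, and the values of $F$ at points more than $t$ apart are independent. It follows that $\E\binom Jj\le(C\Lambda^4n^{-2\epsilon})^j/j!$, and
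\[
\E\exp\langle f,f'\rangle\le\sum_{j\ge0}e^{jy}\,\E\binom Jj\le\exp(Ce^y\Lambda^4n^{-2\epsilon})\to1.
\]
Thus the total variation distance between the two laws tends to zero, and there is a free field $\Phi^*$ which equals $\tilde\Phi+f$ with probability $1-o(1)$.

We now couple the tiling with $\Phi^*$ as in theorem \ref{main}. The function $f$ is bounded by $m$ and has Lipschitz constant at most $m/\Lambda$ in our distance, so its Poisson average at scale $t$ around $v$ is $f(\zeta_v)+o(1)$. By (\ref{main2}) and (\ref{compare}), with probability tending to one and uniformly on $\cV$,
\[
H(v)=F_{t,\infty}(v)+f(\zeta_v)+O(t),\qquad\Phi_1(v)=F_{t,\infty}(v)+F(v)+O(t).
\]
Together with (\ref{fit}) this gives $\max_{\cV}|H-\Phi_1|\le(1+2\epsilon)\mathfrak m$, and theorem \ref{opt} is proved.

\section{Rhombus tilings of a hexagon}
Consider a uniformly random rhombus tiling of a hexagon with sides $\mathsf a,\mathsf b,\mathsf c$, and assume that $(\mathsf a,\mathsf b,\mathsf c)/n$ converges to a point in $(0,\infty)^3$. Set $T=\mathsf a+\mathsf b$ and $d=(\mathsf a-\mathsf b)/2$. The tiling is equivalent to $\mathsf c$ non-intersecting paths with $T$ steps $\pm\frac12$, \cite[sect.~4.1]{Jo}. They start at $\{-\frac{\mathsf c-1}2,\dots,\frac{\mathsf c-1}2\}$ and end at the translate of this set by $d$. The particles in row $s$ are the positions of the paths at time $s$, so that $H$ is the usual centered height function. In (\ref{zs}) we now take
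\[
N_s=s,\quad M_s=T-s,\quad\gamma=\frac{\sqrt{\mathsf{abc}(T+\mathsf c)}}{T^2},\quad b_s=\frac{sd(T+2\mathsf c)}{T^2}-\frac{\mathsf cd}T.
\]

\begin{theorem}
With these definitions, theorems \ref{main} and \ref{opt} and corollary \ref{cor} hold for the hexagon.
\end{theorem}
\begin{proof}
The parameters have the features listed at the end of section 2, so we only have to check (A), (B) and lemma \ref{mean}. Set $e=(s+\mathsf c)/2$, $f=(T-s+\mathsf c)/2$ and $w_e(x)=1/((e-\frac12+x)!\,(e-\frac12-x)!)$. The number of ways to reach the configuration $x$ at time $s$ is a Lindstr\"om-Gessel-Viennot determinant of binomial coefficients. Each entry is $w_e(x_i)$ times a polynomial in $x_i$ of degree $<\mathsf c$, so the determinant is a constant times $\Delta(x)\prod w_e(x_i)$. In the same way the number of continuations is a constant times $\Delta(x)\prod w_f(x_i-d)$. The product gives (B), with the associated Hahn weight of \cite[theorem 4.1]{Jo}. The quotient of the numbers of continuations at times $s+1$ and $s$ gives (A), with $\varsigma_s=1$ and
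\[
\phi^\pm(x)=\frac12\pm\frac{d-x}{2f-1},\qquad\kappa=\frac{T-s-1}{2f-1}.
\]

In the proof of lemma \ref{mean} we now have $F_\pm=(e\mp z)(f\pm(d-z))$, and (\ref{nek}) is replaced by
\[
\E[F_+U+F_-/U]=F_++F_--\mathsf c(T+\mathsf c).
\]
Up to errors $O(n^2/\eta)$ in the coefficients, $\bar\alpha_s$ therefore solves
\[
\frac{(e-z)(f-d+z)}{1-\alpha}+\frac{(e+z)(f+d-z)}\alpha=s(T-s).
\]
Clearing the denominators we can write this as $y_0y_1+\gamma^2T^2=0$, where
\[
y_0=z-s(\alpha-\tfrac12)+\frac{\mathsf cd}T,\qquad y_1=d-z-(T-s)(\alpha-\tfrac12)+\frac{\mathsf cd}T.
\]
The substitution $y_0=\gamma T\zeta$, $y_1=-\gamma T/\zeta$ gives $z=z_s(\zeta)$ and $\alpha=\frac12+z_{s+1}(\zeta)-z_s(\zeta)$. Hence the roots are $\alpha_s(z)$ and a point $\alpha^*$ in the closure of $\HH$ on the sphere. The discriminant is $T^2((z-b_s)^2-4a_s^2)$. The largest coefficient is of order $n^2$, because the polynomial equals $\gamma^2T^2$ at the bounded point where $y_1=0$. Thus (\ref{roots}) holds, and the root $\alpha_s$ is selected by the same continuity argument as before.
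\end{proof}

\begin{thebibliography}{BoGG}

\bibitem[BLR]{BLR} N. Berestycki, B. Laslier, G. Ray, {\it Dimers and imaginary geometry}, Ann. Probab. {\bf 48} (2020).

\bibitem[BF]{BF} A. Borodin, P. L. Ferrari, {\it Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. {\bf 325} (2014).

\bibitem[BGG]{BGG} A. Borodin, V. Gorin, A. Guionnet, {\it Gaussian asymptotics of discrete $\beta$-ensembles}, Publ. Math. IH\'ES {\bf 125} (2017).

\bibitem[BoGG]{BoGG} G. Borot, V. Gorin, A. Guionnet, {\it Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.

\bibitem[BD]{BD} J. Breuer, M. Duits, {\it Universality of mesoscopic fluctuations for orthogonal polynomial ensembles}, Comm. Math. Phys. {\bf 342} (2016).

\bibitem[BG]{BG} A. Bufetov, V. Gorin, {\it Fluctuations of particle systems determined by Schur generating functions}, Adv. Math. {\bf 338} (2018).

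\bibitem[Ch1]{Ch1} S. Chatterjee, {\it Stein's method for concentration inequalities}, Probab. Theory Related Fields {\bf 138} (2007).

\bibitem[Ch2]{Ch2} S. Chatterjee, {\it A new approach to strong embeddings}, Probab. Theory Related Fields {\bf 152} (2012).

\bibitem[CJY]{CJY} S. Chhita, K. Johansson, B. Young, {\it Asymptotic domino statistics in the Aztec diamond}, Ann. Appl. Probab. {\bf 25} (2015).

\bibitem[Du]{Du} M. Duits, {\it On global fluctuations for non-colliding processes}, Ann. Probab. {\bf 46} (2018).

\bibitem[EMZ]{EMZ} R. Eldan, D. Mikulincer, A. Zhai, {\it The CLT in high dimensions: quantitative bounds via martingale embedding}, Ann. Probab. {\bf 48} (2020).

\bibitem[FKG]{FKG} C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, {\it Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. {\bf 22} (1971).

\bibitem[GH]{GH} V. Gorin, J. Huang, {\it Dynamical loop equation}, Ann. Probab. {\bf 52} (2024), arXiv:2205.15785.

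\bibitem[Hu1]{Hu1} J. Huang, {\it Height fluctuations of random lozenge tilings through nonintersecting random walks}, arXiv:2011.01751.

\bibitem[Hu2]{Hu2} J. Huang, {\it Height fluctuation for lozenge tilings of polygons}, arXiv:2609.04789.

\bibitem[IS]{IS} Yu. I. Ingster, I. A. Suslina, {\it Nonparametric Goodness-of-Fit Testing Under Gaussian Models}, Springer, 2003.

\bibitem[Jo]{Jo} K. Johansson, {\it Non-intersecting paths, random tilings and random matrices}, Probab. Theory Related Fields {\bf 123} (2002), arXiv:math/0011250.

\bibitem[Ke]{Ke} R. Kenyon, {\it Dominos and the Gaussian free field}, Ann. Probab. {\bf 29} (2001).

\bibitem[KMT]{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, {\it An approximation of partial sums of independent RV's and the sample DF, I, II}, Z. Wahrsch. Verw. Gebiete {\bf 32} (1975) and {\bf 34} (1976).

\bibitem[LP]{LP} G. Lambert, E. Paquette, {\it Strong approximation of Gaussian $\beta$ ensemble characteristic polynomials: the hyperbolic regime}, Ann. Appl. Probab. {\bf 33} (2023).

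\bibitem[Pe]{Pe} L. Petrov, {\it Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field}, Ann. Probab. {\bf 43} (2015).

\end{thebibliography}

\end{document}
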